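\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}^n_+}
\def\Sb{\mathbb{S}^{n-1}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\bn{\bar\nabla}
\def\ep{\varepsilon}
\def\tr{\operatorname{tr}}
\def\osc{\operatorname{osc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}{\Large The asymptotic Plateau problem for constant\\ scalar curvature in anti-de Sitter space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{5mm}

\noindent{\small{\bf Abstract:}
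We classify the entire spacelike hypersurfaces of constant scalar curvature less than $-n(n-1)$ in anti-de Sitter space of any dimension $n+1\geq 3$. Such a hypersurface is determined by its scalar curvature, its boundary at infinity and the sign of its mean curvature. The necessary and sufficient condition for existence is the divergence of an integral which measures the null segments of the boundary. The solution is obtained from explicit subsolutions and supersolutions by Perron's method, and its smoothness is proved without any convexity. As an application, both ends of every quasi-Fuchsian anti-de Sitter spacetime are foliated by Cauchy hypersurfaces of constant scalar curvature.}

\noindent{\small{\bf Keywords:} scalar curvature equation; anti-de Sitter space; asymptotic Plateau problem; Perron's method; necessary and sufficient conditions}

\noindent{\small{\bf 2020 MSC.} 35J60, 53C42, 53C50}

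\section{Introduction}

This paper is concerned with the asymptotic Plateau problem
\begin{eqnarray}
\label{eq1}\sigma_2(\kappa[u])&=&c\ \ \mbox{in}\ \ \Sp,\\
\label{eq2}u&=&\varphi\ \ \mbox{on}\ \ \Sb=\partial\Sp,
\end{eqnarray}
where $n\geq2$, $c>0$ is a constant, and $\Sp$ is the open hemisphere of points $y=(y',y_{n+1})\in\mathbb{S}^n$ with $\rho(y):=y_{n+1}>0$. The graph of $u$ lies in anti-de Sitter space
$$\mathrm{AdS}=\Sp\times\R,\qquad \bar g=\rho^{-2}(g_{\mathbb{S}^n}-dt^2).$$
It is required to be spacelike, that is, $|Du|<1$ in the round metric. We write $\kappa[u]=(\kappa_1,\dots,\kappa_n)$ for the eigenvalues of $\bn\nu$, where $\nu$ is the future unit normal, and $\sigma_2(\kappa)=\sum_{i<j}\kappa_i\kappa_j$. The function $\varphi$ must be $1$-Lipschitz for the spherical distance $d$. Its graph is denoted by $\Lambda$.

By the Gauss equation the scalar curvature of the graph is $-n(n-1)-2\sigma_2$. Thus \eqref{eq1} describes the entire spacelike hypersurfaces of constant scalar curvature less than $-n(n-1)$; for $n=2$ these are the $K$-surfaces. The mean curvature $H=\sum\kappa_i$ of a solution never vanishes, because $H^2=|\kappa|^2+2c$. After a reflection of time we may therefore assume that $\kappa[u]$ lies in
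$$\Gamma_2=\{\kappa\in\R^n\,|\,H>0,\ \sigma_2(\kappa)>0\}.$$
A \emph{classical solution} will mean a spacelike $u\in C^2(\Sp)\cap C^0(\overline{\Sp})$ with $\kappa[u]\in\Gamma_2$ which satisfies \eqref{eq1} and \eqref{eq2}.

For the mean curvature the corresponding problem is well understood. Bonsante and Schlenker \cite{BSch} constructed maximal hypersurfaces, and Andersson, Barbot, B\'eguin and Zeghib \cite{ABBZ} obtained constant mean curvature foliations of spatially compact spacetimes. Existence and uniqueness for general boundaries are due to Seppi, Smith and Toulisse \cite{SST} in the maximal case and to Trebeschi \cite{Tr} for any constant.

For the scalar curvature, the results in AdS concern $n=2$. In 2011, Barbot, B\'eguin and Zeghib \cite{BBZ} foliated the complement of the convex core of a spatially compact spacetime by $K$-surfaces. In 2018, Bonsante and Seppi \cite{BS} treated general boundary curves. Their surfaces contain a lightlike triangle at each ``sawtooth'' of $\Lambda$. They proved uniqueness for quasicircles, among surfaces with bounded principal curvatures.

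In Minkowski space the theory has reached all dimensions. After work of Urbas \cite{U}, Bayard \cite{Ba1}, Smith \cite{Sm} ($n=3$) and Bonsante, Seppi and Smillie \cite{BSS} ($n=2$), Bayard and Seppi \cite{BaS} proved existence in every regular domain other than a wedge, and extended the flat case of \cite{BBZ} to every $n$. Their curvature estimate uses a strictly convex upper barrier. Likewise, Gerhardt's theorem \cite{G} for spatially compact spacetimes assumes barriers and a strictly convex function between them. Recently Bayard \cite{Ba2} studied the Dirichlet problem for prescribed scalar curvature in AdS. To our knowledge, problem \eqref{eq1}, \eqref{eq2} for general boundaries and the extension of the AdS foliation theorem of \cite{BBZ} have remained open for $n\geq3$. We settle both here.

For $\theta\in\Sb$ and a unit vector $e\perp\theta$ in $\R^n$, let
$$R_\theta(e)=\max\{s\in[0,\pi]\,|\,\varphi(\theta\cos s+e\sin s)=\varphi(\theta)-s\}.$$
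This is the length of the past null segment of $\Lambda$ which starts above $\theta$ in the direction $e$. Let $de$ be the uniform probability measure on the sphere $\mathbb{S}^{n-2}$ of such directions, and set $1/0=+\infty$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $n\geq2$, $c>0$, and let $\varphi$ be $1$-Lipschitz. The problem \eqref{eq1}, \eqref{eq2} has a classical solution if and only if
\begin{equation}\label{cond}
\int_{\mathbb{S}^{n-2}}\frac{de}{R_\theta(e)}=+\infty\quad\mbox{for every}\ \theta\in\Sb.
\end{equation}
The solution is unique and belongs to $C^\infty(\Sp)$.
\end{theorem}

\begin{remark}
Condition \eqref{cond} holds whenever $\Lambda$ is acausal, that is, contains no null segment. For $n=2$ it says that no point of $\Lambda$ is the upper end of two null segments with opposite directions, which is the sawtooth condition of \cite{BS}. The uniqueness statement requires no bound on the curvature.
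\end{remark}

\begin{remark}
Let $\varphi=-d(\cdot,\mathbb{S}^{p-1})$ for a great sphere $\mathbb{S}^{p-1}\subset\Sb$, $1\leq p\leq n-1$. Then \eqref{cond} holds exactly when $p\geq2$. The solutions are products of hyperbolic spaces of dimensions $p$ and $n-p$, with principal curvatures $\cot s$ and $-\tan s$. So for $n\geq3$ solutions need not be convex.
\end{remark}

To describe what happens for an arbitrary $\varphi$ we use viscosity solutions. Let $f=\sigma_2$ in $\Gamma_2$ and $f=0$ outside $\Gamma_2$. This function is continuous and nondecreasing in each $\kappa_i$.

\begin{definition}
A $1$-Lipschitz function $u$ on $\overline{\Sp}$ is a viscosity subsolution (resp. supersolution) of \eqref{eq1} if $f(\kappa[\psi](y))\geq c$ (resp. $\leq c$) whenever a $C^2$ function $\psi$ with $|D\psi(y)|<1$ touches $u$ locally from above (resp. below) at $y\in\Sp$. It is a viscosity solution if it is both.
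\end{definition}

The smallest and the largest $1$-Lipschitz extensions of $\varphi$ are
$$V^-(y)=\max_{\theta}\,(\varphi(\theta)-d(y,\theta)),\qquad V^+(y)=\min_\theta\,(\varphi(\theta)+d(y,\theta)),$$
and $\Omega=\{V^-<t<V^+\}$ is the invisible domain of $\Lambda$. By the convex hull of $\Lambda$ we mean the intersection of the closed half-spaces which are bounded by totally geodesic spacelike hypersurfaces and contain $\Lambda$ at infinity.

\begin{theorem}\label{thm2}
For every $c>0$ and every $1$-Lipschitz $\varphi$, the problem \eqref{eq1}, \eqref{eq2} has a unique viscosity solution $u_c=u_{c,\varphi}$.
\end{theorem}

\begin{theorem}\label{thm3}
The open set $\OO=\{u_c>V^-\}$ does not depend on $c$. In $\OO$ the function $u_c$ is smooth and spacelike and satisfies \eqref{eq1}. As $c$ ranges over $(0,+\infty)$, the spacelike parts of the graphs of $u_{c,\varphi}$ and $-u_{c,-\varphi}$ form a continuous foliation of $\Omega\setminus\mathcal{K}$, where $\mathcal{K}$ is a closed subset of the convex hull of $\Lambda$.
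\end{theorem}

The rest of the graph of $u_c$ consists of pieces of null hyperplanes. They are given by an explicit Poisson integral in Proposition \ref{prop-contact}.

A maximal globally hyperbolic, spatially compact AdS spacetime is a quotient of some $\Omega$ by a group of isometries preserving $\Lambda$ and the time orientation. It is called quasi-Fuchsian if $\Lambda$ is acausal; see \cite{M,Bar}.

\begin{corollary}\label{cor}
Let $M$ be a quasi-Fuchsian AdS spacetime of dimension $n+1\geq3$. For each $S<-n(n-1)$, $M$ has exactly two spacelike Cauchy hypersurfaces of constant scalar curvature $S$, one for each sign of $H$. These hypersurfaces foliate the complement of a closed subset of the convex core.
\end{corollary}

Our use of barriers and Perron's method parallels the work of Dai, Bao and Wang \cite{DBW} on exterior problems for Hessian quotient equations, which follows Caffarelli and Li \cite{CL}. There one builds both subsolutions and supersolutions from profiles of one variable, matches them at infinity, and applies Perron's method. Here radial solutions fix the values at infinity. A subsolution with an exponential profile, together with a matching supersolution, decides where the solution touches a null hyperplane, and this produces \eqref{cond}.

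The hardest step is regularity, since no convex barrier is available. We show that $u_{c/2}>u_c$ in $\OO$ by deforming $u_c$ along a Hamilton--Jacobi flow which preserves subsolutions. A member of the Perron family of $u_{c/2}$ then serves as the cutoff in a Pogorelov type estimate.

Several other ideas are borrowed. Renormalizing by isometries, so that a maximal distance is attained, is used for maximal submanifolds in \cite{SST}, as is a continuity method among entire solutions. Lemma \ref{lem-grad} follows \cite{CY,Ba1}, and Lemma \ref{lem-alex} follows Shankar and Yuan \cite{SY}. The auxiliary function in Lemma \ref{lem-ham} is modelled on the doubling test function of \cite{SY}. Combining a comparison function with a Pogorelov estimate is a known strategy for Hessian equations; see Chou and Wang \cite{CW}, Mooney \cite{Mo}, and the recent interior estimates of Qiu and Yan \cite{QY}. Interior estimates for $\sigma_2(D^2u)=1$ in every dimension were obtained in a 2026 preprint of Li and Wu. We do not use these recent estimates.

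In Section 2 we prove Theorem \ref{thm2}. Section 3 determines the contact set with null hyperplanes, and Section 4 contains the interior estimates. Theorems \ref{thm1} and \ref{thm3} and Corollary \ref{cor} are proved in Section 5. The Appendix collects the standard facts that we use.

\section{Proof of Theorem \ref{thm2}}

Let $\ip{\cdot}{\cdot}$ be the form of signature $(n,2)$ on $\R^{n+2}$. The map
$$(y,t)\mapsto X=\rho^{-1}(y',\cos t,\sin t)$$
is a local isometry of AdS onto $\{\ip XX=-1\}$. Inside scalar products we identify a point with its image, and a boundary point $(\theta,t)$ with the null vector $(\theta,\cos t,\sin t)$. The pole of $\Sp$ is denoted by $o$.

All isometries below preserve the time orientation. They act transitively on future unit vectors. They extend to the boundary and preserve the causal relation $t_2-t_1\geq d(y_1,y_2)$. Hence they map graphs of $1$-Lipschitz functions to such graphs, and they preserve viscosity subsolutions and supersolutions. Uniform limits preserve these two classes as well.

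For $P=(y_P,t_P)\in\mathrm{AdS}$ and $0\leq\tau<\pi$, define
$$\omega_{P,\tau}(y)=t_P+\arccos\big(y'\cdot y_P'+\rho(y)\rho(y_P)\cos\tau\big).$$
For $\tau>0$ its graph consists of the endpoints of the future timelike geodesics of length $\tau$ from $P$. On it $\ip XP=-\cos\tau$, and all principal curvatures equal $\cot\tau$. The function $\omega_{P,\tau}$ increases with $\tau$, and
\begin{equation}\label{omega}
\begin{gathered}
\omega_{P,\tau}=t_P+d(y_P,\cdot)\ \mbox{on}\ \Sb,\qquad \omega_{P,\tau}(y_P)\leq t_P+\tau,\\
|D\omega_{P,\tau}|^2\leq1-\rho(y_P)^2\sin^2\tau.
\end{gathered}
\end{equation}
Let $\tau_c\in(0,\pi/2)$ satisfy $\binom n2\cot^2\tau_c=c$. The functions $\omega_{P,\tau_c}$ are the radial solutions of \eqref{eq1}.

\begin{lemma}\label{lem-height}
If $u$ is a subsolution and $u\leq t_P+d(y_P,\cdot)$ on $\Sb$, then $u\leq\omega_{P,\tau_c}$.
\end{lemma}

\begin{proof}
For $\tau>\tau_c$, a positive maximum of $u-\omega_{P,\tau}$ would be interior and would give $f(\cot\tau,\dots,\cot\tau)\geq c$, which is false. Let $\tau\to\tau_c$.
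\end{proof}

\begin{lemma}\label{lem-comp}
Let $u$ be a subsolution and $v$ a supersolution of \eqref{eq1}. If $u\leq v$ on $\Sb$, then $u\leq v$ in $\Sp$.
\end{lemma}

\begin{proof}
Since $v$ is $1$-Lipschitz, Lemma \ref{lem-height} applies to every $P$ in the graph of $v$. Let $\delta\in[0,\tau_c]$ be the least number such that $u\leq\omega_{P,\delta}$ for all such $P$. If $\delta=0$, then $u\leq v$.

Suppose $\delta>0$. There are points $P_j$ in the graph of $v$ and numbers $\delta_j\to\delta$ such that the graphs of $u$ and $\omega_{P_j,\delta_j}$ meet at some $P_j'\in\mathrm{AdS}$. Apply an isometry which takes $P_j$ to $(o,0)$ and $P_j'$ to $(o,\delta_j)$, and pass to a uniformly convergent subsequence. We obtain a subsolution $\tilde u$ and a supersolution $\tilde v$ with
$$\tilde u(y)-\tilde v(z)\leq\Phi(y,z):=\arccos\big(y'\cdot z'+\rho(y)\rho(z)\cos\delta\big),$$
and equality holds at $(o,o)$. In the coordinates $y',z'$ we have $D\Phi(o,o)=0$ and
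$$\Phi(y,y)=\delta-\tan(\delta/2)|y'|^2+O(|y'|^4).$$
Lemma \ref{A3}(i) gives limiting jets $(0,A)$ of $\tilde u$ from above and $(0,B)$ of $\tilde v$ from below, with $A\leq B-\tan(\delta/2)I$. At $o$, the principal curvatures of a graph with zero gradient are the eigenvalues of its Hessian. Hence $c\leq f(A)<f(B)\leq c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Uniqueness follows from Lemma \ref{lem-comp}. For existence we use a restricted Perron family, which will be needed again in Section 4.

A \emph{patch} is a smooth spacelike function with $f(\kappa)\geq c$, defined either on $\Sp$ or on a closed ball in $\Sp$. Let $\mathcal{W}_c$ be the set of $1$-Lipschitz functions $w$ with $w\leq\varphi$ on $\Sb$ and the following property: there are finitely many patches such that, at each $y\in\Sp$, one of them is defined near $y$ and touches $w$ from below at $y$. The members of $\mathcal{W}_c$ are subsolutions, and $\mathcal{W}_c$ is closed under finite maxima. Set
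\begin{equation}\label{perron}
u_c=\sup\{w\,|\,w\in\mathcal{W}_c\}.
\end{equation}

Given $\theta\in\Sb$ and a small $\ep>0$, choose $P$ with $d(y_P,-\theta)=\ep$ and $t_P=\varphi(\theta)-\pi-\ep$. By \eqref{omega}, $\omega_{P,\tau_c}\leq\varphi(\theta)-d(\theta,\cdot)\leq\varphi$ on $\Sb$, and $\omega_{P,\tau_c}(\theta)\geq\varphi(\theta)-2\ep$. So $u_c$ is $1$-Lipschitz and satisfies \eqref{eq2}. By equicontinuity it is a uniform limit of members of $\mathcal{W}_c$, and is therefore a subsolution.

If $u_c$ is not a supersolution, there are a small closed ball $B$ centered at some $y_0$, a patch $\psi$ on $B$ and $\ep>0$ such that $\psi(y_0)=u_c(y_0)$ and $\psi+2\ep<u_c$ on $\partial B$. Take $w\in\mathcal{W}_c$ with $w>u_c-\ep$, and replace it in $B$ by $\max\{w,\psi+\ep\}$. The new function belongs to $\mathcal{W}_c$ and exceeds $u_c$ at $y_0$, which is impossible.
\end{proof}

Time translations are isometries, so Lemma \ref{lem-comp} also gives
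\begin{equation}\label{stab}
\sup|u_{c,\varphi}-u_{c,\tilde\varphi}|\leq\sup|\varphi-\tilde\varphi|,\qquad u_c\leq u_{c'}\ \ \mbox{if}\ c'\leq c.
\end{equation}

\section{Null hyperplanes, subsolutions and supersolutions}

If $\osc\varphi=\pi$, then $\varphi(\theta)-\varphi(-\theta)=\pi$ for some $\theta$. In that case $R_\theta\equiv\pi$ and $V^-=u_c=V^+$, so \eqref{cond} fails and $\OO$ is empty. In this section we assume $\osc\varphi<\pi$, and we denote the graph of $u_c$ over $\Sp$ by $\Sigma$.

The part of $\Sigma$ where $u_c=V^-$ is the union over $\theta$ of its intersections with the null hyperplanes
$$N=N_\theta=\{t=\varphi(\theta)-d(y,\theta)\}.$$
Fix $\theta$. We may assume $\theta=(1,0,\dots,0)$ and $\varphi(\theta)=0$. Set $\xi=(\theta,1,0)$ and
$$\mathbb{H}=\{z\in\R^{n+2}\,|\,\ip zz=-1,\ z_1=z_{n+1}=0,\ z_0:=-z_{n+2}>0\},$$
a hyperbolic space of dimension $n-1$. Each point of $N$ is uniquely $z+b\xi$ with $z\in\mathbb{H}$ and $b\in\R$. Here $b/z_0=\cot|t|$, and $b$ increases to the future.

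For a function $g$ on $\mathbb{H}$, let $\mathcal{S}_g=\{z+g(z)\xi\}$. Its induced metric is that of $\mathbb{H}$. So its mean curvature vector in AdS is
\begin{equation}\label{mcv}
\Delta X-(n-1)X=(\Delta g-(n-1)g)\,\xi .
\end{equation}

For $e\in\mathbb{S}^{n-2}$, let $\hat e=(e,0,-1)$ and $\gamma(e)=\cot R_\theta(e)$. The function $\gamma$ is lower semicontinuous and bounded below, and it may take the value $+\infty$. For $0<s<\pi$, the boundary point $(\theta\cos s+e\sin s,-s)$ of $N$ is a positive multiple of $\hat e+(\cot s)\xi$. It belongs to $\Lambda$ if and only if $\cot s\geq\gamma(e)$.

The kernel $K(z,e)=|\ip z{\hat e}|^{1-n}$ satisfies
\begin{equation}\label{poisson}
\Delta_zK=(n-1)K,\qquad \int K(z,e)\,\hat e\,de=z .
\end{equation}
The first identity is a direct computation. The second is clear when $z_0=1$. It follows for all $z$ by Lorentz invariance, since the integrand is homogeneous of degree $2-n$ in $\hat e$. Define
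$$G(z)=\int K(z,e)\gamma(e)\,de .$$
If the integral in \eqref{cond} diverges at $\theta$, then $G\equiv+\infty$. Otherwise $G$ is smooth and $\Delta G=(n-1)G$. We begin with the supersolution.

\begin{lemma}\label{lem-super}
If $G$ is finite, then $\Sigma$ contains every point $z+b\xi$ with $b\geq G(z)$.
\end{lemma}

\begin{proof}
By \eqref{poisson},
$$z+b\xi=\int K(z,e)\,(\hat e+\gamma(e)\xi)\,de+(b-G(z))\xi .$$
Since $\varphi$ is $1$-Lipschitz, any two points of $\Lambda$ have nonpositive scalar product. Hence such a point $(y,t)$ has nonpositive scalar product with every point of $\Lambda$, that is,
$$\cos(t-\varphi(\theta'))\geq\cos d(y,\theta')>-1\quad\mbox{for all}\ \theta'\in\Sb .$$
As $b\to+\infty$, the number $t-\varphi(\theta')$ tends to $-\varphi(\theta')\in(-\pi,\pi)$. By continuity it lies in $(-\pi,\pi)$ for all $b\geq G(z)$, and so $|t-\varphi(\theta')|\leq d(y,\theta')$. Therefore the $1$-Lipschitz function
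$$v(y)=\inf\{t_1+d(y,y_1)\,|\,(y_1,t_1)\in\mathcal{S}_G\}$$
satisfies $v\geq\varphi$ on $\Sb$.

We claim that $v$ is a supersolution. Let a spacelike $\psi$ touch $v$ from below at $y$. The infimum is attained at a point $(y_1,t_1)$ of the closure of $\mathcal{S}_G$. If $y_1\neq y$, then $v$ decreases at unit rate from $y$ towards $y_1$, which contradicts $|D\psi|<1$. So $(y,v(y))\in\mathcal{S}_G$, and the restriction of $\psi-t$ to $\mathcal{S}_G$ has a local maximum there.

By \eqref{mcv}, $\mathcal{S}_G$ has zero mean curvature. It follows from \eqref{amb} that the second fundamental form of the graph of $\psi$ has nonpositive trace on $T\mathcal{S}_G$. By Lemma \ref{A1}(iii), $\kappa[\psi]\notin\Gamma_2$, and the claim follows.

Lemma \ref{lem-comp} now gives $-d(\cdot,\theta)\leq u_c\leq v$, so $\mathcal{S}_G\subset\Sigma$. Since $u_c$ is $1$-Lipschitz, $\Sigma$ also contains the future null rays of $N$ starting from $\mathcal{S}_G$.
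\end{proof}

Next we construct the subsolution.

\begin{lemma}\label{lem-sub}
Let $X_*=z_*+b_*\xi\in\Sigma$, and let $g$ be smooth near $z_*$. Suppose that $g(z_*)=b_*$ and that $b\geq g(z)$ on $\Sigma\cap N$ near $X_*$. Then $\Delta g\leq(n-1)g$ at $z_*$.
\end{lemma}

\begin{proof}
Suppose not. After subtracting a term of fourth order from $g$, we may assume that $X_*$ is the only nearby point of $\Sigma\cap N$ with $b=g(z)$. Extend $b-g(z)$ to a smooth function $r$ near $X_*$ in AdS, and let $a=-\ip X\xi$. Near $X_*$ we have $N=\{a=0\}$ and $\partial_ta>0$, and $a\geq0$ on $\Sigma$. Moreover,
$$|\bn a|^2=a^2,\qquad \bn^2a=a\bar g,\qquad \bn a=-\xi\ \ \mbox{and}\ \ dr(\xi)=1\ \ \mbox{on}\ N.$$
Let $\Pi=\ker da\cap\ker dr$. At $X_*$ this is $T\mathcal{S}_g$. Since $r=0$ on $\mathcal{S}_g$, \eqref{mcv} gives $-\tr_\Pi\bn^2r=\Delta g-(n-1)g>0$ there. Fix a compact neighborhood $U$ of $X_*$ in which $\Pi$ is spacelike and $-\tr_\Pi\bn^2r\geq\ep_0>0$. Fix $\delta>0$ with $r>\delta$ on $\Sigma\cap N\cap\partial U$, and set
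$$\zeta=\ep\,(e^{-Mr}-e^{-M\delta})-a .$$
We choose $M$ large first, and then let $\ep\to0$.

We have $\zeta(X_*)>0$. On the compact set $\Sigma\cap\partial U\cap\{r\leq\delta\}$ the function $a$ is positive. So $\zeta\leq0$ on $\Sigma\cap\partial U$ for small $\ep$, and $\zeta|_{\Sigma\cap U}$ has a positive interior maximum at some $X_\ep$. At this point put $\ep'=\ep Me^{-Mr}$. Then $0\leq a\leq\ep'/M$, and
$$d\zeta=-da-\ep'dr,\qquad |\bn\zeta|^2=-2\ep'(1+o(1)),\qquad \partial_t\zeta<0 .$$
Hence the level set of $\zeta$ through $X_\ep$ is locally a spacelike graph which touches $\Sigma$ from below. By \eqref{amb} its second fundamental form is
$$(1+o(1))\sqrt{\ep'/2}\;B,\qquad B=M\,dr^2-\bn^2r-\frac a{\ep'}\,\bar g .$$

Its tangent space is the orthogonal sum of $\Pi$ and $\R Y$, where $dr(Y)=1$ and $Y\to\xi$. The tangential gradient of $r$ has squared length
$$|\bn r|^2-\frac{\ip{\bn r}{\bn\zeta}^2}{|\bn\zeta|^2}=\frac{1+o(1)}{2\ep'},$$
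so $|Y|^2=2\ep'(1+o(1))$. Therefore the level set satisfies
\begin{align*}
\sigma_2&=\tfrac14\Big(B(Y,Y)\tr_\Pi B-\big|B(Y,\cdot)|_\Pi\big|^2\Big)+o(1)\\
&\geq\tfrac14\big((M-C)(\ep_0-n/M)-C\big)+o(1),
\end{align*}
with $C$ independent of $M$. Its mean curvature tends to $+\infty$. For large $M$ this gives $f>c$, which is impossible because $u_c$ is a supersolution.
\end{proof}

\begin{prop}\label{prop-contact}
We have $\Sigma\cap N=\{z+b\xi\,|\,b\geq G(z)\}$. Consequently $\OO$ is independent of $c$, and $\OO=\Sp$ if and only if \eqref{cond} holds.
\end{prop}

\begin{proof}
Let $\gamma_0\leq\gamma$ be continuous and let $G_0=\int K\gamma_0\,de$. By Lemma \ref{lem-super} and monotone convergence, it suffices to prove $b\geq G_0(z)$ on $\Sigma\cap N$.

By \eqref{poisson}, $z_0^{-1}K(z,\cdot)$ is a probability density. It concentrates at $e$ when $z/z_0\to\hat e$. So $G_0/z_0$ is bounded, and it tends to $\gamma_0(e)$ in this limit.

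Consider a sequence in $\Sigma\cap N$ which converges to a boundary point. The limit belongs to $\Lambda$, and it has the form $(\theta\cos s+e\sin s,-s)$ with $0\leq s<\pi$. If $s=0$, then $b/z_0\to+\infty$. If $s>0$, then $z/z_0\to\hat e$ and $b/z_0\to\cot s\geq\gamma_0(e)$. Hence, for every $\ep>0$, the function $b-G_0+\ep z_0$ is positive outside a compact subset of $\Sigma\cap N$.

If this function had a negative minimum $-m$, then $g=G_0-\ep z_0-m$ would contradict Lemma \ref{lem-sub}, since $\Delta g-(n-1)g=(n-1)m>0$. Now let $\ep\to0$.
\end{proof}

\section{Interior estimates}

Throughout this section $u_j$ are smooth classical solutions of \eqref{eq1} whose boundary values converge uniformly to $\varphi$. By \eqref{stab}, $u_j\to u:=u_{c,\varphi}$ uniformly. All estimates are meant for large $j$, with constants independent of $j$.

On a graph we compute in an orthonormal principal frame $e_i$ with $\kappa_1\geq\dots\geq\kappa_n$. The second fundamental form is $h$, and subscripts on functions denote covariant derivatives. We write
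$$F_i=H-\kappa_i,\quad Q=\sum F_i\kappa_i^2,\quad Lv=\sum F_iv_{ii},\quad |v|_F^2=\sum F_iv_i^2,$$
$$\mu=-\ip{\partial_t}\nu=\rho^{-1}(1-|Du|^2)^{-1/2}.$$
The letter $x$ denotes local coordinates on $\Sp$.

\begin{lemma}\label{lem-grad}
On each compact subset of $\OO$ we have $|Du_j|\leq\lambda$ for some $\lambda<1$.
\end{lemma}

\begin{proof}
Let $y_0\in\OO$. Choose $P=(y_0,t_P)$ and $\tau\in(0,\tau_c)$ with $V^-(y_0)<t_P<u(y_0)-\tau$. By \eqref{omega}, the set $\{u_j\geq\omega_{P,\tau}\}$ is compact in $\Sp$. On the graph over this set, let
$$l=\ip XP,\qquad m=\ip\nu P,\qquad \eta=l+\cos\tau .$$
By Lemma \ref{lem-height}, $-1<l<0$ and $0\leq\eta<1$. The vector $-\bn l$ is future timelike, so $m=dl(\nu)>0$.

Consider a maximum point of $\eta^\beta m$, and suppose that $m>1$ there. By \eqref{lm}, $0<|\nabla l|<m$ and $\kappa_il_i=-(\beta m/\eta)l_i$. Thus $\nabla l$ is a principal direction with curvature $-\beta m/\eta$. Lemma \ref{A1}(ii) gives
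$$Q\geq H\beta^2/\eta,\qquad |m|_F^2/m^2\leq F_n\kappa_n^2\leq\vartheta Q,$$
where $\vartheta=\vartheta(n)<1$. Using \eqref{lm} again,
$$0\geq L(\log m+\beta\log\eta)\geq\Big(1-\big(1+\tfrac1\beta\big)\vartheta\Big)Q-2c-\frac{(n-1)\beta H}{\eta}.$$
Since $H\geq\sqrt{2c}$, this is impossible when $\beta=\beta(n,c)$ is large. Hence $\eta^\beta m\leq1$. Near $y_0$ we have $\eta\geq1/C$ and $m\geq\mu/C$, so $\mu\leq C$.
\end{proof}

\begin{lemma}\label{lem-alex}
The function $u$ has a second order Taylor expansion at almost every point of $\OO$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $x_0\in\OO$, and let $\nu_0$ be a future unit vector at $(x_0,u(x_0))$. Put $l=-\ip X{\nu_0}$ and $m=-\ip\nu{\nu_0}$ on the graph of $u_j$. By Lemma \ref{lem-grad}, $1/2\leq m\leq C$ in a neighborhood of $x_0$. We claim that for every ball $B_r(x_1)$ in this neighborhood with $r\leq1$,
\begin{equation}\label{lin}
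\sup_{B_{r/2}(x_1)}|\nabla l|\leq CM/r,\qquad M:=\sup_{B_r(x_1)}|l|+r^2 .
\end{equation}

Let $s=|\nabla l|$, $\eta=1-|x-x_1|^2/r^2$ and $A=\max(\eta s)^2/(18M^2)$. We must bound $Ar^2$, so assume it is large. The function $W=\eta^2s^2+A(l+2M)^2$ has an interior maximum, at which $\eta^2s^2\geq9AM^2$. There, by \eqref{lm},
$$\eta^2l_i(m\kappa_i+l)+\eta\eta_is^2+A(l+2M)l_i=0 .$$
For an index with $|l_i|\geq s/\sqrt n$ this gives $\eta^2m\kappa_i\leq M(1+C\sqrt A/r-A)<0$. So $F_i\geq H$, and $|l|_F^2\geq Hs^2/n$.

Also by \eqref{lm}, $L(s^2)\geq2m^2Q-CM$ and $Ll\geq-CHM$. The mixed term in $L(\eta^2s^2)$ satisfies
$$8\sum F_i\eta\eta_il_i(m\kappa_i+l)\geq-2\eta^2m^2Q-CHs^2/r^2-CHMs/r .$$
Since $s^2\geq9AM^2\geq M$ and $s\geq M$, we obtain
$$0\geq LW\geq Hs^2\,(2A/n-C/r^2).$$
This proves \eqref{lin}. The estimate passes to the limit $u$ as a Lipschitz bound.

\emph{Step 2.} Integrate $\Delta l=nl+mH$ against a cutoff function. This bounds $\int H$ locally. Since $|h|\leq H$, the $u_j$ are bounded in $W^{2,1}_{loc}(\OO)$, and $Du\in BV_{loc}(\OO)$. By the $L^1$-differentiability of $BV$ functions \cite[Chapter 6]{EG}, for almost every $x_0$ there is a quadratic polynomial $q$, agreeing with $u$ to first order at $x_0$, such that
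$$\int_{B_r(x_0)}|u-q|=o(r^{n+2}).$$

Take $x_0=0$, and let $\nu_0$ be the normal to the graph of $q$ at $0$. Let $l$ and $\bar l$ be the restrictions of $-\ip X{\nu_0}$ to the graphs of $u$ and $q$. Then $\bar l$ is smooth, $\bar l=O(|x|^2)$, and $|l-\bar l|$ is comparable to $|u-q|$. In particular $\int_{B_{2r}}|l|\leq Cr^{n+2}$.

Let $x_1$ maximize $(2r-|x|)^n|l|$ in $B_{2r}$, and let $r_1=r-|x_1|/2$. Then $|l|\leq2^n|l(x_1)|$ in $B_{r_1}(x_1)$. Either $|l(x_1)|\leq r_1^2$, or \eqref{lin} shows that $|l|\geq|l(x_1)|/2$ in $B_{r_1/C}(x_1)$. In both cases $r_1^n|l(x_1)|\leq Cr^{n+2}$, so $\sup_{B_r}|l|\leq Cr^2$.

By \eqref{lin} once more, the functions $r^{-2}(l-\bar l)(rx)$ are uniformly Lipschitz on $B_1$. They tend to zero in $L^1$, hence uniformly. Thus $u-q=o(|x|^2)$.
\end{proof}

In local coordinates, write $\sigma_2(\kappa[w])=\mathcal{F}(x,Dw,D^2w)$, and let $\LL$ be the linearization of this operator at $w$. The norm $|p|$ of a covector is taken in the round metric. We now construct the Hamiltonian.

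\begin{lemma}\label{lem-ham}
Let $B'\subset\Sp$ be a closed coordinate ball, let $\lambda'<1$, and set $\mathcal{B}=\{(x,p)\,|\,x\in B',\ |p|\leq\lambda'\}$. Let $k\in C^\infty(B')$ satisfy $\partial_{x_1}k>0$. There is a smooth function $\psi(x,p)$ with $\psi_{pp}>0$ and the following property. If $a$ is large, and $M$ is large depending on $a$, then $\chi=e^{M(ak+\psi)}$ satisfies
$$\LL\big[\chi(x,Dw)\big]>0$$
for every smooth $w$, at every point where $(x,Dw)\in\mathcal{B}$, $\kappa[w]\in\Gamma_2$, $\sigma_2=c$ and $d\sigma_2=0$.
\end{lemma}

\begin{proof}
Let $q=p_1-b/\mu$, where $1/\mu=\rho\sqrt{1-|p|^2}$. Fix $b>0$ so small that $q_p\cdot k_x>0$ on $\mathcal{B}$. Let $\psi=e^{Nq}$. Since $q_{pp}>0$, we have $\psi_{pp}>0$. From now on all functions are evaluated at $p=Dw$.

In coordinates $h=\mu D^2w+O(1)$, where the remainder and the induced metric are smooth functions of $(x,Dw)$. Hence $|\mu_i|\leq C(1+|\kappa_i|)$ and
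$$|\LL(\partial_{x_1}w)|=|\mathcal{F}_{x_1}|\leq C\sum F_i(1+|\kappa_i|).$$
By \eqref{jac}, $\LL(-1/\mu)=Q+(n-1)H$. Therefore $\LL q\geq\frac b2Q-CH$.

Since $H\leq CQ$ by Lemma \ref{A1}(i), \eqref{jac} also gives
\begin{equation}\label{drift}
|\LL v-\mu Lv|\leq C\sqrt Q\,|v|_F
\end{equation}
for every $v$. As $L\psi=N\psi(Lq+N|q|_F^2)$, we can fix $N$ so large that $L\psi\geq2\ep_1Q-CH$ for some $\ep_1>0$.

Let $\phi=ak+\psi$ with $a\geq1$. By \eqref{amb}, $Lk\geq-CH$. Applying \eqref{drift} to $\chi$, we get
\begin{equation}\label{Lchi}
\frac{\LL\chi}{M\mu\chi}\geq\ep_1Q-CaH+(M-C)|\phi|_F^2 ,
\end{equation}
with $C$ independent of $a$ and $M$.

Let $Y$ be the tangent vector with coordinate components $\psi_p/\mu$, and let $Y_i=\ip Y{e_i}$. Then
$$\phi_i=ak_i+\kappa_iY_i+O(1),\qquad \sum k_iY_i=\psi_p\cdot k_x/\mu\geq1/C .$$
So for some $i$, after changing the sign of $e_i$ if necessary, both $k_i$ and $Y_i$ lie in a fixed interval $[1/C_1,C_1]$. There are two cases.

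Case 1: $\kappa_i<-a/(2C_1^2)$. Then $F_i\geq H$ and $Q\geq Ha^2/(4C_1^4)$. The right side of \eqref{Lchi} is positive when $a$ is large and $M\geq C$.

Case 2: $\kappa_i\geq-a/(2C_1^2)$. For large $a$ we have $\phi_i\geq(1+|\kappa_i|)/C$. By Lemma \ref{A1}(i), $|\phi|_F^2\geq H/C$. The right side of \eqref{Lchi} is positive when $M$ is large depending on $a$.
\end{proof}

\begin{lemma}\label{lem-sep}
Let $v=u_{c/2,\varphi}$. Then $u<v$ in $\OO$.
\end{lemma}

\begin{proof}
We know that $u\leq v$. Let $Z=\{y\in\OO\,|\,u=v\}$. Suppose $u$ has a second order Taylor polynomial $q$ at $x_0\in Z$. It is spacelike at $x_0$ and satisfies $f(\kappa[q])\geq c$ there. Then $q-\ep|x-x_0|^2$ touches $v$ from below with $f>c/2$, which is impossible. By Lemma \ref{lem-alex}, $Z$ has measure zero.

Assume $Z\neq\emptyset$. Then some coordinate ball $B_R(\bar x)\subset\subset\OO$ misses $Z$ and has a point $x_0\in Z$ on its boundary. Set
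$$k=R^2-|x-\bar x|^2-|x-x_0|^2 .$$
Then $k(x_0)=0$, and $k<0$ at the other points of $Z$ in the chart. After rotating the coordinates, choose concentric closed balls $B\subset\subset B'\subset\OO$ about $x_0$ with $\partial_{x_1}k>0$ on $B'$. By Lemma \ref{lem-grad}, $|Du_j|\leq\lambda<\lambda'<1$ on $B'$.

Take $\chi$ from Lemma \ref{lem-ham}, with $a$ so large that $ak<-\osc_{\mathcal{B}}\psi$ on $Z\cap\partial B$. Then there are $\gamma\in\R$ and $\ep>0$ such that, on $\mathcal{B}$,
\begin{equation}\label{gap}
\chi(x_0,p)\geq\gamma+\ep,\qquad \chi(x,p)\leq\gamma-\ep\ \ \mbox{for}\ x\ \mbox{near}\ Z\cap\partial B .
\end{equation}

Regard $B'$ as a subset of a flat torus. Extend $\chi$ from $\mathcal{B}$ to a smooth Hamiltonian with $\chi_{pp}>0$ and superlinear growth. Extend the $u_j$ from $B'$ to smooth functions with uniformly bounded gradients. Let $U(x,s)$ be the solution of
$$U_s=\chi(x,D_xU),\qquad U(\cdot,0)=u_j,$$
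given by Lemma \ref{A4}. Since $\chi$ is conserved along characteristics, their speeds are bounded independently of $j$. So there is $s_0>0$, independent of $j$, such that each characteristic which ends in $B$ at a time $s\leq s_0$ stays in the interior of $\mathcal{B}$. For $x\in B$ and $s\leq s_0$, it follows that $|D_xU|\leq\lambda'$ and
\begin{equation}\label{speed}
s\min_{|p|\leq\lambda'}\chi(x,p)\leq U(x,s)-u_j(x)\leq s\max_{|p|\leq\lambda'}\chi(x,p).
\end{equation}

We claim that $U(\cdot,s)$ is a subsolution of \eqref{eq1} inside $B$. By Sard's theorem, almost every $x\in B$ is a regular value of $z\mapsto x(s;z)$. Take a maximizing characteristic ending at such an $x$. By Lemma \ref{A4}, $D_zx$ is invertible along it at all times in $[0,s]$. The neighboring characteristics therefore define a smooth solution $\tilde U\leq U$ near this curve, with $\tilde U(x,s)=U(x,s)$. Along the curve,
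$$\frac{d}{ds}\,\sigma_2(\kappa[\tilde U])=\LL\big[\chi(x,D\tilde U)\big]-\chi_p\cdot D\sigma_2(\kappa[\tilde U]).$$
The third derivatives of $\tilde U$ cancel on the right side. When $\kappa\in\Gamma_2$, ellipticity lets us change them so that $d\sigma_2=0$. By Lemma \ref{lem-ham}, the right side is thus positive whenever $\kappa\in\Gamma_2$ and $\sigma_2=c$. Hence $f(\kappa[\tilde U])\geq c$ along the whole curve. So the semiconvex function $U(\cdot,s)$ satisfies $f\geq c$ almost everywhere, and the claim follows from Lemma \ref{A3}(ii).

Let $W=U(\cdot,s)-\gamma s$. By \eqref{gap} and \eqref{speed},
$$W(x_0)\geq u_j(x_0)+\ep s,\qquad W\leq u_j-\ep s\ \ \mbox{near}\ Z\cap\partial B .$$
On the rest of $\partial B$ we have $W\leq u_j+Cs$, and $v-u$ has a positive lower bound. Fix $s$ small and then $j$ large. We get $W<v$ on $\partial B$ and $W(x_0)>v(x_0)$. Replacing $v$ by $\max\{v,W\}$ in $B$ gives a subsolution for the constant $c/2$ which contradicts Lemma \ref{lem-comp}.
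\end{proof}

\begin{prop}\label{prop-conv}
In $\OO$ the function $u$ is smooth and spacelike, and it solves \eqref{eq1} with $\kappa[u]\in\Gamma_2$. Moreover, $u_j\to u$ in $C^\infty_{loc}(\OO)$.
\end{prop}

\begin{proof}
\emph{Step 1.} Let $y_0\in\OO$ and $v=u_{c/2,\varphi}$. By Lemma \ref{lem-sep} and \eqref{perron}, some $w\in\mathcal{W}_{c/2}$ satisfies $w(y_0)>u(y_0)$. Subtracting a small constant, we may also assume $w<v$ on $\overline{\Sp}$. By Proposition \ref{prop-contact}, $v=u$ on $\overline{\Sp}\setminus\OO$. So the sets $\{w\geq u_j\}$ lie in a fixed compact subset of $\OO$, on which $\mu\leq C$.

Let $\tilde w$ be one of the patches of $w$, and let $\zeta=\tilde w(y)-t$. We restrict the form $B_M=\bn^2\zeta+M\,d\zeta^2$ to a spacelike hyperplane $\Pi$. If $\Pi=\ker d\zeta$, its eigenvalues lie in $\Gamma_2$ by \eqref{amb}. Otherwise
$$\sigma_2(B_M|_\Pi)=\sigma_2(B_0|_\Pi)+M\,\big|d\zeta|_\Pi\big|^2\,\tr_{\Pi\cap\ker d\zeta}B_0 ,$$
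and the last trace is positive by Lemma \ref{A1}(iii). So the eigenvalues again lie in $\Gamma_2$ for large $M$.

This property is open in $\Pi$, monotone in $M$ and independent of $t$. By compactness there are $M$ and $\ep_0>0$ such that $B_M-\ep_0\bar g$ has eigenvalues in $\Gamma_2$ for all the patches and all the hyperplanes with $\mu\leq C$ over our compact set. By \eqref{amb} and Lemma \ref{A1}(iii), the function $\eta=e^{M\zeta}-1$ satisfies
\begin{equation}\label{cutoff}
L\eta\geq\ep_1H-C,\qquad \eta+|\nabla\eta|\leq C
\end{equation}
on the graph of $u_j$ over that set, wherever $\eta>0$. Here $\ep_1>0$.

\emph{Step 2.} Consider a maximum point of $(e^{M(w-u_j)}-1)^\beta H$ in $\{w>u_j\}$. Replacing $w$ by a patch which touches it from below, we get a local maximum of $\eta^\beta H$. Put $b_i=H_i/H=-\beta\eta_i/\eta$ and $\mathcal{D}=|\nabla h|^2-|\nabla H|^2$. By \eqref{simons} and \eqref{cutoff},
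$$0\geq\frac{\mathcal{D}}H+Q-CH+\frac{\beta(\ep_1H-C)}\eta-\Big(1+\frac1\beta\Big)\sum F_ib_i^2 .$$
Fix $\beta\geq2$ large. Then either $H\leq C$, or
\begin{equation}\label{pog}
\frac{\mathcal{D}}H+Q\leq\frac32\sum F_ib_i^2,\qquad |b_i|\leq\frac C\eta .
\end{equation}

Differentiating $H^2-|h|^2=2c$ gives $HH_i=\sum_k\kappa_kh_{kki}$. Hence $H_i^2\leq\sum_kh_{kki}^2$ and $F_iH_i=\sum_{k\neq i}(\kappa_k-\kappa_i)h_{kki}$. By the Codazzi equation and the Cauchy--Schwarz inequality,
$$\mathcal{D}\geq2\sum_i\sum_{k\neq i}h_{kki}^2,\qquad F_i^2H_i^2\leq\sum_k(\kappa_k-\kappa_i)^2\,\sum_{k\neq i}h_{kki}^2 .$$
Let $\delta=\delta(n)>0$ be small.

Case 1: $|\kappa_i|>\delta H$ for some $i\geq2$. Then $Q\geq H^3/C$ by Lemma \ref{A1}(i), and \eqref{pog} gives $\eta H\leq C$.

Case 2: $|\kappa_i|\leq\delta H$ for all $i\geq2$. For these $i$, both $F_iH$ and $\sum_k(\kappa_k-\kappa_i)^2$ equal $(1+O(\delta))H^2$. So $\mathcal{D}/H\geq\frac32\sum_{i\geq2}F_ib_i^2$. Now \eqref{pog} gives $F_1\kappa_1^2\leq\frac32F_1b_1^2$, and again $\eta H\leq C$.

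Thus $|\kappa|\leq H\leq C$ near $y_0$. The equation $\sqrt{\mathcal{F}}=\sqrt c$ is then uniformly elliptic there, and it is concave in the second derivatives. The Evans--Krylov and Schauder estimates \cite{GT} complete the proof.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}

It remains to produce smooth approximating solutions.

\begin{lemma}\label{lem-bdd}
Let $\varphi\in C^\infty(\Sb)$ satisfy $|D\varphi|\leq\lambda<1$, and let $u$ be a smooth classical solution. Then $\sup|Du|<1$ and $\sup|\kappa[u]|<+\infty$.
\end{lemma}

\begin{proof}
For $\theta\in\Sb$, take the unit vector at $\theta$ which points out of $\Sp$ and has tangential part $D\varphi(\theta)$. Let $\bar y\in\mathbb{S}^n$ be the point at distance $\ep$ in this direction. The function $\varphi+d(\bar y,\cdot)$ on $\Sb$ has a critical point at $\theta$, with value $\varphi(\theta)+\ep$. By the triangle inequality it is at least this large outside the ball of radius $2\ep/(1-\lambda)$ about $\theta$. Inside that ball the Hessian of $d(\bar y,\cdot)$ along $\Sb$ is at least $1/(C\ep)$, because $\bar y$ has distance at least $\ep/C$ from $\Sb$. So for a small $\ep$ independent of $\theta$, the minimum is attained at $\theta$.

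Let $P=(-\bar y,\varphi(\theta)+\ep-\pi)$. Then $\omega_{P,\tau_c}\leq\varphi$ on $\Sb$, with equality at $\theta$. By Lemma \ref{lem-comp} and \eqref{omega}, there is $\lambda'<1$ such that
\begin{equation}\label{lower}
u(y)\geq\varphi(\theta)-\lambda'd(y,\theta)\quad\mbox{for all}\ y,\theta .
\end{equation}

Given $y\in\Sp$, apply an isometry which takes $X=(y,u(y))$ to $(o,0)$ and the unit vector $T=\rho\,\partial_t$ at $X$ to $\partial_t$. Call the new solution $\tilde u$ and its boundary values $\tilde\varphi$. Then $|\tilde\varphi|<\pi/2$. The image of $\xi=(\theta,\varphi(\theta))$ has time coordinate $\tilde t$ given by
$$\tan\tilde t=\frac{\ip\xi T}{\ip\xi X}=\frac{\rho(y)\sin\alpha}{\cos\alpha-\cos d},\qquad \alpha=\varphi(\theta)-u(y),\quad d=d(y,\theta).$$
If $\alpha\leq0$, this is nonpositive. If $\alpha>0$, then $\alpha\leq\lambda'd$ by \eqref{lower}, so the denominator is at least $d^2/C$, while the numerator is at most $d^2$. Hence $\tilde\varphi\leq\pi/2-\ep_0$ with $\ep_0>0$ independent of $y$. In other words, $\tilde u(o)-\tilde V^-(o)\geq\ep_0$.

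Every sequence of such solutions $\tilde u$ therefore has a uniformly convergent subsequence for whose limit $o\in\OO$. By Proposition \ref{prop-conv}, $|D\tilde u(o)|$ stays away from $1$ and $\kappa[\tilde u](o)$ stays bounded. These are $|Du(y)|$ and $\kappa[u](y)$.
\end{proof}

\begin{lemma}\label{lem-smooth}
If $\varphi\in C^\infty(\Sb)$ and $|D\varphi|<1$, then $u_{c,\varphi}$ is a smooth classical solution.
\end{lemma}

\begin{proof}
Let $I$ be the set of $s\in[0,1]$ for which $u_{c,s\varphi}$ is a smooth classical solution. It contains $0$, since $u_{c,0}=\omega_{(o,-\pi/2),\tau_c}$. It is closed by Propositions \ref{prop-contact} and \ref{prop-conv}. To prove that it is open, let $s\in I$ and $u=u_{c,s\varphi}$.

We use the hyperbolic metric $\hat g=\rho^{-2}g_{\mathbb{S}^n}$ on $\Sp$, its connection $\hat\nabla$, and its spaces $C^{k,\alpha}$ of functions with bounded H\"older norms. All covariant derivatives of $\log\rho$ of positive order are bounded. Put $p=\rho^{-1}du$, so that $|p|_{\hat g}=|Du|$. The induced metric is $\hat g-p\otimes p$, and
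$$h=(1-|p|_{\hat g}^2)^{-1/2}\big(\rho^{-1}\hat\nabla^2u+E(p,d\log\rho)\big)$$
with $E$ a polynomial. By Lemma \ref{lem-bdd}, $|\hat\nabla^2u|\leq C\rho$. Applying the Evans--Krylov and Schauder estimates to $(u-u(y))/\rho(y)$ in unit balls, we get $|\hat\nabla^ku|\leq C_k\rho$ for all $k\geq1$. A smooth extension $\bar\varphi$ of $\varphi$ to $\overline{\Sp}$ obeys bounds of the same form. So
$$\Psi(\ep,v)=\sigma_2(\kappa[u+\ep\bar\varphi+\rho v])$$
is a smooth map from a neighborhood of $0$ in $\R\times C^{2,\alpha}$ to $C^{0,\alpha}$.

By \eqref{jac}, $D_v\Psi(0,0)v=J(\mu\rho v)$, where $J=L-Q-(n-1)H$. Multiplication by $\mu\rho$ is an isomorphism of $C^{2,\alpha}$. The operator $J$ is uniformly elliptic with coefficients bounded in $C^{0,\alpha}$, and its zeroth order coefficient is at most $-\sqrt{2c}$. Solving Dirichlet problems on large balls, with constants as barriers, shows that $J:C^{2,\alpha}\to C^{0,\alpha}$ is onto. It is injective by the maximum principle applied to $\pm v+\delta\log\rho$, $\delta\to0$.

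The implicit function theorem now gives a classical solution with boundary values $(s+\ep)\varphi$ for all small $\ep$. It is smooth by Schauder theory. Hence $I$ is open, and $I=[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The first assertion was proved in Section 3. By averaging over small rotations and multiplying by $1-1/j$, we approximate $\varphi$ uniformly by smooth functions with $|D\varphi_j|<1$. Lemma \ref{lem-smooth} and Proposition \ref{prop-conv} give the second assertion. As $u_c$ is spacelike in $\OO$, we also have $u_c<V^+$ there.

By compactness and uniqueness, $u_c$ depends continuously on $c$. It is strictly decreasing in $c$ on $\OO$, because a smooth solution cannot touch from below one with a smaller constant. Lemma \ref{lem-height} with $P=(y,V^-(y))$ gives $u_c\leq V^-+\tau_c$, so $u_c\to V^-$ as $c\to+\infty$. Hence the spacelike parts foliate $\{V^-<t<u^-\}$, where $u^-=\lim_{c\to0}u_c$. In the same way, those of $-u_{c,-\varphi}$ foliate $\{u^+<t<V^+\}$, where $u^+=-\lim_{c\to0}u_{c,-\varphi}$.

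A spacelike function touching $-u_{c',-\varphi}$ from below has $H<0$. So $-u_{c',-\varphi}$ is a supersolution for every $c$, and $u^-\leq u^+$. Set $\mathcal{K}=\{u^-\leq t\leq u^+\}$.

Every totally geodesic spacelike hypersurface is the graph of some $\omega_{P,\pi/2}$. If its boundary values are at most $\varphi$, then $u_c\geq\omega_{P,\tau_c}$, and so $u^-\geq\omega_{P,\pi/2}$. Together with the reflected statement, this shows that $\mathcal{K}$ lies in the convex hull.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
If \eqref{cond} holds, then $\OO=\Sp$ by Section 3, and $u_c$ is a smooth classical solution by Theorem \ref{thm3}. Conversely, a classical solution is a viscosity solution, so it equals $u_c$. Since it is spacelike, it lies strictly above $V^-$. Thus $\OO=\Sp$, and \eqref{cond} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both $\varphi$ and $-\varphi$ satisfy \eqref{cond}. An inextendible causal curve in $\Omega$ runs from the graph of $V^-$ to that of $V^+$. So the spacelike Cauchy hypersurfaces of $\Omega$ are exactly the entire spacelike graphs with boundary $\Lambda$. By uniqueness, each solution is invariant under the group. The corollary now follows from Theorems \ref{thm1} and \ref{thm3}.
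\end{proof}

\section{Appendix}

We keep the notation of Section 4.

\begin{lemma}\label{A1}
Let $\kappa\in\Gamma_2$ and $\sigma_2(\kappa)=c$. Then $0<F_i<2H$, and the following hold.

{\rm(i)} $F_i\geq H/(2n^2)$ for $i\geq2$, and $F_1\kappa_1^2\geq H(2c+\kappa_n^2)/(2n^2)$. In particular, $H\leq CQ$ and $H\leq CF_i(1+\kappa_i^2)$ for all $i$, with $C=C(n,c)$.

{\rm(ii)} If $\kappa_i<0$, then $H\kappa_i^2\leq F_i\kappa_i^2\leq F_n\kappa_n^2\leq\vartheta Q$, where $\vartheta=4n^2/(4n^2+1)$.

{\rm(iii)} A symmetric form $B$ with eigenvalues in $\Gamma_2$ has positive trace on every hyperplane, and $\sum F_iB_{ii}>0$.
\end{lemma}

\begin{proof}
We have $|\kappa|<H$, $\kappa_1\geq H/n$ and
$$F_i(H+\kappa_i)=2c+\sum_{k\neq i}\kappa_k^2 .$$
This gives (i). Then $F_n\kappa_n^2\leq2H\kappa_n^2\leq4n^2F_1\kappa_1^2$, which gives (ii). Part (iii) follows from $|B|<\tr B$, $|\kappa|<H$ and the Cauchy--Schwarz inequality.
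\end{proof}

\begin{lemma}\label{A2}
On a spacelike hypersurface of AdS, the restriction of an ambient function $\zeta$ satisfies
\begin{equation}\label{amb}
\nabla^2\zeta=\bn^2\zeta+d\zeta(\nu)\,h .
\end{equation}
Suppose that $\sigma_2\equiv c$. For a constant vector $E$ with $\ip EE=-1$, the functions $l=\ip XE$ and $m=\ip\nu E$ satisfy
\begin{equation}\label{lm}
\begin{gathered}
m_i=\kappa_il_i,\qquad |\nabla l|^2=m^2+l^2-1,\qquad l_{ik}=l\delta_{ik}+mh_{ik},\\
Ll=(n-1)Hl+2cm,\qquad Lm=2cl+Qm .
\end{gathered}
\end{equation}
Moreover,
\begin{equation}\label{simons}
LH\geq|\nabla h|^2-|\nabla H|^2+HQ-(n-1+2c)H^2 .
\end{equation}
Finally, at any point of a spacelike graph where $d\sigma_2=0$,
\begin{equation}\label{jac}
\LL v=\big(L-Q-(n-1)H\big)(\mu v)=\mu Lv+2\sum F_i\mu_iv_i .
\end{equation}
\end{lemma}

\begin{proof}
Formulas \eqref{amb} and \eqref{lm} follow from the Gauss, Weingarten and Codazzi equations, together with $\sum F_i=(n-1)H$ and $\sum F_i\kappa_i=2c$.

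The Ricci identity reads $h_{kkii}=h_{iikk}-(\kappa_k-\kappa_i)(1+\kappa_i\kappa_k)$. Multiply by $F_i$, sum over $i$ and $k$, and use $\Delta\sigma_2=0$. This gives
$$LH=|\nabla h|^2-|\nabla H|^2+HQ-(n-1)H^2-2c|h|^2+2nc,$$
and \eqref{simons} follows.

Under a normal variation $\psi\nu$, the shape operator varies by $\nabla^2\psi-\psi(h^2+I)$. The normal part of $v\partial_t$ is $\mu v\nu$, and the tangential part contributes nothing where $d\sigma_2=0$. This is the first equality in \eqref{jac}. The second follows from $\LL1=0$.
\end{proof}

\begin{lemma}\label{A3}
{\rm(i)} Let $u,v$ be continuous and $\Phi\in C^2$. Suppose that $u(x)-v(z)-\Phi(x,z)$ has a local maximum at $(0,0)$. For every $\ep>0$ there are $(D_x\Phi,A)\in\bar J^{2,+}u(0)$ and $(-D_z\Phi,B)\in\bar J^{2,-}v(0)$ with $\operatorname{diag}(A,-B)\leq D^2\Phi(0,0)+\ep I$.

{\rm(ii)} A semiconvex function with $|Du|\leq\lambda<1$ which satisfies $f(\kappa[u])\geq c$ almost everywhere satisfies this inequality in the viscosity sense.
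\end{lemma}

\begin{proof}
Part (i) is \cite[Theorem 3.2]{CIL}. Part (ii) follows from the theorems of Alexandrov and Jensen, see \cite[Appendix]{CIL}.
\end{proof}

\begin{lemma}\label{A4}
Let $\chi\in C^\infty(\mathbb{T}^n\times\R^n)$ be superlinear in $p$ with $\chi_{pp}>0$, and let $U_0\in C^\infty(\mathbb{T}^n)$. Let $(x(s;z),p(s;z))$ solve $\dot x=-\chi_p$, $\dot p=\chi_x$ with initial value $(z,DU_0(z))$. Then
$$U(x,s)=\max\Big\{U_0(z)+\int_0^s(\chi-p\cdot\chi_p)\,ds'\ \Big|\ x(s;z)=x\Big\}$$
is well defined, locally Lipschitz, and semiconvex in $x$. If $z$ is a maximizer for $(x,s)$, then $D_zx(s';z)$ is invertible for $0\leq s'<s$. If in addition $U$ is differentiable at $(x,s)$, then $D_xU=p(s;z)$ and $U_s=\chi(x,D_xU)$ there.
\end{lemma}

\begin{proof}
See \cite[Chapter 6]{CS}, applied to $-U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBZ} L. Andersson, T. Barbot, F. B\'eguin, A. Zeghib, Cosmological time versus CMC time in spacetimes of constant curvature, Asian J. Math. 16 (2012).

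\bibitem{Bar} T. Barbot, Deformations of Fuchsian AdS representations are quasi-Fuchsian, J. Differential Geom. 101 (2015).

\bibitem{BBZ} T. Barbot, F. B\'eguin, A. Zeghib, Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes, application to the Minkowski problem in the Minkowski space, Ann. Inst. Fourier 61 (2011).

\bibitem{Ba1} P. Bayard, Entire spacelike hypersurfaces of prescribed scalar curvature in Minkowski space, Calc. Var. Partial Differential Equations 26 (2006).

\bibitem{Ba2} P. Bayard, The Dirichlet problem for the prescribed scalar curvature in Anti-de Sitter space, arXiv:2606.07360.

\bibitem{BaS} P. Bayard, A. Seppi, Entire hypersurfaces of constant scalar curvature in Minkowski space, arXiv:2408.10042.

\bibitem{BSch} F. Bonsante, J.-M. Schlenker, Maximal surfaces and the universal Teichm\"uller space, Invent. Math. 182 (2010).

\bibitem{BS} F. Bonsante, A. Seppi, Area-preserving diffeomorphisms of the hyperbolic plane and $K$-surfaces in anti-de Sitter space, J. Topol. 11 (2018).

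\bibitem{BSS} F. Bonsante, A. Seppi, P. Smillie, Entire surfaces of constant curvature in Minkowski 3-space, Math. Ann. 374 (2019).

\bibitem{CL} L. Caffarelli, Y.Y. Li, An extension to a theorem of J\"orgens, Calabi, and Pogorelov, Comm. Pure Appl. Math. 56 (2003).

\bibitem{CS} P. Cannarsa, C. Sinestrari, Semiconcave Functions, Hamilton--Jacobi Equations, and Optimal Control, Birkh\"auser, 2004.

\bibitem{CY} S.Y. Cheng, S.T. Yau, Maximal space-like hypersurfaces in the Lorentz--Minkowski spaces, Ann. of Math. 104 (1976).

\bibitem{CW} K.S. Chou, X.J. Wang, A variational theory of the Hessian equation, Comm. Pure Appl. Math. 54 (2001).

\bibitem{CIL} M.G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{DBW} L. Dai, J. Bao, B. Wang, The exterior Dirichlet problems of Hessian quotient equations, arXiv preprint, June 2022.

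\bibitem{EG} L.C. Evans, R.F. Gariepy, Measure Theory and Fine Properties of Functions, CRC Press, 1992.

\bibitem{G} C. Gerhardt, Hypersurfaces of prescribed scalar curvature in Lorentzian manifolds, J. Reine Angew. Math. 554 (2003).

\bibitem{GT} D. Gilbarg, N.S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.

\bibitem{M} G. Mess, Lorentz spacetimes of constant curvature, Geom. Dedicata 126 (2007).

\bibitem{Mo} C. Mooney, Strict 2-convexity of convex solutions to the quadratic Hessian equation, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{QY} G. Qiu, J. Yan, Interior estimates for Hessian quotient equations, arXiv:2609.24549.

\bibitem{SST} A. Seppi, G. Smith, J. Toulisse, On complete maximal submanifolds in pseudo-hyperbolic space, arXiv preprint, 2023.

\bibitem{SY} R. Shankar, Y. Yuan, Hessian estimates for the sigma-2 equation in dimension four, Ann. of Math. 201 (2025).

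\bibitem{Sm} G. Smith, Constant scalar curvature hypersurfaces in $(3+1)$-dimensional GHMC Minkowski spacetimes, J. Geom. Phys. 128 (2018).

\bibitem{Tr} E. Trebeschi, Constant mean curvature hypersurfaces in Anti-de Sitter space, Int. Math. Res. Not. (2024).

\bibitem{U} J. Urbas, The Dirichlet problem for the equation of prescribed scalar curvature in Minkowski space, Calc. Var. Partial Differential Equations 18 (2003).

\end{thebibliography}

\end{document}
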